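\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,stmaryrd,enumitem}
\usepackage[margin=3.2cm]{geometry}
\usepackage{hyperref}
\setlist[itemize]{leftmargin=*}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\I}{\mathbf{I}}
\newcommand{\mass}{\mathbb{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\de}{\partial}
\newcommand{\cur}[1]{\llbracket #1\rrbracket}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\res}{\mathbin{\llcorner}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{thm*}{Theorem}

\begin{document}
\title[A Weyl law for integral cycles]{A Weyl law for integral cycles:\\ an equivariant approach}
\author{Claude}
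\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Weyl law for the volume spectrum of integral cycles, taken up to a global change of orientation, on every closed oriented Riemannian manifold and for cycles of any positive dimension and codimension at least two. In codimension two, this is the spectrum singled out by the $O(2)$ symmetry of the Ginzburg--Landau and Yang--Mills--Higgs energies. Unlike cycles mod $2$, integral cycles carry a flux which obstructs cutting and pasting. We remove it with a Borsuk--Ulam argument.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{General overview and statement of the problem}
Min-max theory produces minimal submanifolds from families of cycles which cannot be deformed to have small volume. Gromov arranged the resulting critical values into a sequence, the \emph{volume spectrum}, and conjectured that it obeys an analogue of Weyl's law for eigenvalues \cite{Gro}. For hypersurfaces this was proved by Liokumovich, Marques and Neves \cite{LMN}, and it led to the density of minimal hypersurfaces for generic metrics \cite{IMN}. Gaspar and Guaraco obtained the corresponding law for the Allen--Cahn energy \cite{GG}.

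In codimension two, the place of the Allen--Cahn energy is taken by the Ginzburg--Landau and $U(1)$-Yang--Mills--Higgs energies. De Philippis and Pigati \cite{DP} showed that these energies overlook no non-degenerate minimal submanifold: under the natural topological assumptions, each one is a concentration set of critical points. To use them for existence theory as in codimension one, we also need global information on min-max values. Here a new feature appears. Both energies $\Gamma$-converge to the mass of \emph{integral} cycles \cite{ABO,PPS}, while the volume spectrum is normally built from cycles mod $2$. This leads to the following question.

\begin{center}
\emph{Do integral cycles of higher codimension obey a Weyl law on closed manifolds?}
\end{center}

For cycles mod $2$, the law holds in Euclidean domains \cite{LMN}. On manifolds, it was proved for $1$-cycles by Guth--Liokumovich \cite{GL} in dimension three and by Staffa \cite{St} in all dimensions; see the recent preprint \cite{Wk} for $k$-cycles. The case of integral cycles of codimension two is recorded as open by Shibata \cite{Sh}.

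The upper bounds in \cite{LMN,GL,St} are obtained by cutting an efficient Euclidean family into pieces and reassembling them in the manifold. Mod $2$, the loose ends are cheap to close, because a chain lying in a grid has at most the mass of the grid. Over $\Z$ this fails. A cycle may cross a piece with a net flux comparable to its mass, and closing it then costs as much as the cycle itself. We overcome this with two observations:
\begin{itemize}
\item under a change of orientation the mass is even and the flux is odd, so the flux can be removed, to any fixed accuracy, by sacrificing a bounded amount of equivariant cohomology;
\item once the flux is small, rounding a real primitive brings the multiplicities down to a bounded size, and the mass of a grid becomes a useful bound again.
\end{itemize}
Our result is the following; see Theorem \ref{main} for the precise form.

\begin{thm*}
On a closed oriented $n$-manifold $N$, for $1\le m\le n-2$, the $p$-th width of the integral $m$-cycles, taken up to sign, is asymptotic to $\alpha\vol(N)^{m/n}p^{(n-m)/n}$, for a universal constant $\alpha>0$.
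\end{thm*}

Two limits of this result should be stated. First, the symmetry $T\mapsto-T$ is essential to the proof. We do not settle the variant of the question which ignores it and uses only the powers of the fundamental class. Second, the theorem concerns the limiting cycles: we do not prove here that the min-max values of the two energies converge to these widths.

\subsection{Sweepouts by integral cycles}
We use the language of currents as in \cite{Si}. Throughout, $N^n$ is a closed, connected, oriented Riemannian manifold, $1\le m\le n-2$, and $c:=n-m$. Let $U$ be a connected open subset of $N$, or an open cube in $\R^n$. We write $\I_j(U)$ for the integer rectifiable $j$-currents $T$ in $U$ such that $T$ and $\de T$ have finite mass, and $|T|$ for the weight of $T$. Boundaries are taken in $U$, so a cycle is free to reach $\de U$.

A parameter space is a finite simplicial complex $X$, with a simplicial involution $\iota$ mapping no simplex to itself. A cochain is an alternating function $\sigma\mapsto A_\sigma$ of the ordered simplices, and $\delta$ is the coboundary. \emph{All cochains are odd}, that is, $A_{\iota\sigma}=-A_\sigma$. Accordingly, every choice below is made for one oriented simplex in each orbit.

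\begin{definition}
A \emph{family} in $U$ is a sequence $Q=(Q^0,\dots,Q^c)$, where $Q^j$ is a $j$-cochain with values in $\I_{m+j}(U)$, such that
\[
\de Q^0=0,\qquad \de Q^j=\delta Q^{j-1}\quad(1\le j\le c),\qquad \delta Q^c=0.
\]
It is an \emph{$(L,\eta)$-family} if $\mass(Q_v)\le L$ for all vertices $v$, and $\mass(Q_\sigma)\le\eta$ for all simplices $\sigma$ of positive dimension.
\end{definition}

Thus $Q$ assigns a cycle to each vertex, a small filling of the difference to each edge, and so on. This is the chain map which Almgren \cite{Alm} attaches to a continuous family of cycles, after a fine subdivision of $X$.

A family has two characteristic classes. The first is the class $w\in H^1(X/\iota;\Z_2)$ of the double cover. For the second, note that $Q_\sigma$ is an integer-valued function when $\dim\sigma=c$. For a.e.\ $y\in U$, the cocycle $\sigma\mapsto Q_\sigma(y)$ mod $2$ defines a class $\lambda\in H^c(X/\iota;\Z_2)$, which does not depend on $y$ (Lemma \ref{cube}).

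Give $w$ degree $1$ and $\lambda$ degree $c$, and fix one of the following choices of sets $\A_p\subset\Z_2[w,\lambda]$:
\begin{enumerate}[label=(\alph*)]
\item $\A_p$ consists of all nonzero homogeneous polynomials of degree $p$;
\item $\A_p=\{(w^i\lambda^j)^p\}$, for fixed integers $i,j\ge1$.
\end{enumerate}

\begin{definition}
A family is a \emph{$p$-sweepout} if no element of $\A_p$ vanishes in $H^*(X/\iota;\Z_2)$. The \emph{$p$-width} of $U$ is
\[
\omega_p(U):=\sup_{\eta>0}\,\inf\{L:\text{ some $(L,\eta)$-family in $U$ is a $p$-sweepout}\}.
\]
\end{definition}

We only use four properties of these sets:
\begin{itemize}
\item $\A_p\A_q\subseteq\A_{p+q}$;
\item if $P\in\A_p$, then $wP$ divides an element of $\A_{p+1}$, so $\omega_p$ is nondecreasing in $p$;
\item the elements of $\A_p$ have degree at most $Cp$;
\item $\A_c$ contains a multiple of $\lambda$.
\end{itemize}

\begin{rmk}
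Letting $\eta\to0$ amounts to using the equivariant \v Cech cohomology of the sublevel sets of the mass, and (a) records the lowest degree occurring in the ideal-valued index of Fadell--Husseini \cite{FH}. The Allen--Cahn spectrum comes from the action of $O(1)$ on real functions. The energies of codimension two are invariant under $O(2)$: rotations fix the vortex cycle and conjugation reverses it. For $c=2$ the ring $\Z_2[w,\lambda]$ is $H^*(BO(2);\Z_2)$, so (a) is the direct analogue of the usual definition for hypersurfaces. This remark is not used in the proofs.
\end{rmk}

\subsection{Main theorem, strategy and auxiliary results}

\begin{thm}\label{main}
There is a constant $\alpha\in(0,\infty)$, depending only on $n$, $m$ and the choice of $(\A_p)$, such that for every $N$ as above
\[
\lim_{p\to\infty}p^{-c/n}\,\omega_p(N)=\alpha\vol(N)^{m/n}.
\]
\end{thm}

From now on, $C$ denotes constants depending only on $N$ and $(\A_p)$. The existence of the limit for a cube and the lower bound for $N$ follow from the Lusternik--Schnirelmann argument of Gromov, Guth and \cite{LMN}. The substance of the theorem is the next inequality.

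\begin{thm}\label{transplant}
For every small $\epsilon>0$ there exist an integer $q$ and an open cube $\Omega\subset\R^n$, with $\vol(\Omega)\le(1+C\epsilon)\vol(N)$, such that for all large $p$
\[
\omega_p(N)\le(1+C\epsilon)\,\omega_{p+q}(\Omega)+C\epsilon^{m/n}p^{c/n}.
\]
\end{thm}

To prove it, we move small subcubes of $\Omega$ into $N$, where they fill almost all the volume. The loss $q$ is spent on removing the flux. In a collar around each subcube, we replace the cycles by chains in a grid. This multiplies their mass in the collar by a constant, so the collar must carry little mass for \emph{all} parameters at once. We arrange this with the following map. Let $\|y\|:=\max_i|y_i|$ and $K_a:=\{\|y\|<a\}\subset\R^n$.

\begin{thm}\label{squeeze}
For every $\epsilon\in(0,1)$ there exist $\theta\in(0,\epsilon)$, an open set $O\Subset K_{1+\epsilon}$, and a proper $(1+\epsilon)$-Lipschitz map $G:O\to K_{1+\theta}$ of degree one, which is locally $\epsilon$-Lipschitz on $\{\|G\|>1\}$.
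\end{thm}

Finally, a family of chains in a grid has to be made fine, at a cost which is only linear in the number of parameters. Given a $1$-Lipschitz function $\ell:N\to(0,1]$, we say that a triangulation $\T$ of $N$ is \emph{adapted to $\ell$} if each $n$-simplex $\Delta$ has diameter at most $\ell_\Delta:=\min_\Delta\ell$ and, in barycentric coordinates, is $C$-bi-Lipschitz to a regular simplex of side $\ell_\Delta$.

Such triangulations exist. Cut a fixed smooth triangulation into cubes, take the maximal dyadic subcubes on which $\ell$ exceeds a large multiple of the side, and subdivide the resulting cell complex barycentrically. Adjacent cubes have comparable sizes, so only finitely many shapes occur.

The \emph{carrier} of a subset of a simplex of $X$ is the smallest simplex containing it.

\begin{thm}\label{interp}
Let $\T$ be adapted to $\ell$, and let $P$ be a family of simplicial chains of $\T$ over a complex $X$ of dimension at most $k$. Assume that the coefficients of $P^1,\dots,P^c$ are bounded by $C_0$. For a simplex $\sigma$ of $X$, let $Z_\sigma$ be the union of the supports of $P_{\sigma'}$, over the faces $\sigma'\subseteq\sigma$ of positive dimension.

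Then for every $\eta>0$ there is a family $P'$ over a subdivision $X'$, with the same classes $w,\lambda$, such that $\mass(P'_\tau)\le\eta$ whenever $\dim\tau\ge1$ and the following holds. If $x$ is a vertex of $X'$ with carrier $\sigma$, and $v$ is a vertex of $\sigma$, then $P'_x=P_v+\de W$ for some $W\in\I_{m+1}(N)$ with
\begin{equation}\label{interp.bd}
r^{-1}|W|(E)+|\de W|(E)\le CC_0\Big(\sum_{\Delta\subseteq E,\ \Delta\cap Z_\sigma\ne\emptyset}\ell_\Delta^m+kr^m\Big),
\end{equation}
whenever $E$ is a union of $n$-simplices with $\ell_\Delta\le r$.
\end{thm}

Theorems \ref{squeeze} and \ref{interp} take the place of the parametric coarea and isoperimetric inequalities in the scheme of \cite{GL}. The idea of bounding mass by a grid, with a number of exceptional cubes proportional to the number of parameters, goes back to Guth \cite{Gu}. The formula behind Theorem \ref{interp} is Weil's collating formula \cite[\S9]{BT}, with restriction to sets replacing a partition of unity. Theorem \ref{squeeze} is in the spirit of Nash's corrugations and of the width functions of \cite{ACP}.

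\section{The classes of a family and two topological lemmas}

A sequence $A=(A^j)_{j\ge0}$ has \emph{degree $e$} if $A^j$ is a $j$-cochain with values in $(e+j)$-currents. We set
\begin{equation}\label{D}
DA:=\de A-(-1)^{e-m}\delta A,
\end{equation}
which has degree $e-1$. Then $D^2=0$, and families are the integral solutions of $DQ=0$ in degree $m$. An integer $c$-cocycle $\xi$ gives the family $\xi\cur U$, whose only nonzero component is the last one. Adding $DH$ to a family, with $H$ integral, does not change $\lambda$.

\begin{lemma}\label{cube}
Every family in an open cube $\Omega$ has the form $Q=\xi\cur\Omega+DH$, with $\xi$ an integer cocycle and $H$ integral. There is $\eta_0(\Omega)>0$ such that we can take $\xi=0$ for $(\eta_0,\eta_0)$-families.
\end{lemma}

\begin{proof}
We first fill a cycle $T\in\I_j(\Omega)$, with $1\le j<n$. By averaging, there is $a\in\Omega$ with $\int|y-a|^{-j}\,d|T|\le C(\Omega)\mass(T)$. Consider the dilations centered at $a$, with factors $t\in[1,\infty)$. The current swept out by $T$ has mass at most $C(\Omega)\mass(T)$ in $\Omega$. The dilated cycle has mass in $\Omega$ tending to $0$ as $t\to\infty$, and the points of $\de\Omega$ never enter $\Omega$. Up to sign, the swept current is thus a filling of $T$.

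Now choose successively $H^0,\dots,H^{c-1}$, where $H^j$ fills the cycle $Q^j-\delta H^{j-1}$ (and $H^{-1}:=0$). Then $Q^c-\delta H^{c-1}$ consists of $n$-cycles, so it equals $\xi\cur\Omega$ by the constancy theorem. For an $(\eta_0,\eta_0)$-family we get $|\xi|\le C(\Omega)\eta_0$, hence $\xi=0$ if $\eta_0$ is small.
\end{proof}

In particular $\lambda$ is locally, hence globally, independent of the point $y$. It is also preserved by restriction to smaller open sets.

\begin{lemma}\label{LS}
If $U_1,\dots,U_J\subseteq U$ are disjoint, open and connected, then
\[
\omega_{p_1+\dots+p_J}(U)\ge\sum_i\omega_{p_i}(U_i).
\]
\end{lemma}

\begin{proof}
Let $L_i<\omega_{p_i}(U_i)$, and let $Q$ be a $(\sum_i L_i,\eta)$-family in $U$. Let $X_i$ be the full subcomplex on the vertices with $|Q_v|(U_i)\le L_i$. Every vertex belongs to some $X_i$. If $\eta$ is small, some $P_i\in\A_{p_i}$ vanishes on $X_i/\iota$. The union of the open stars of the vertices of $X_i$ deformation retracts equivariantly onto $X_i$, and these open sets cover $X$. Hence $P_1\cdots P_J$ vanishes on $X/\iota$.
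\end{proof}

The next lemma is the only place where the class $w$ is spent.

\begin{lemma}\label{flux}
Let $\Omega'\Subset\Omega$ be open cubes and $\beta>0$. There exist an integer $q$, linear maps $h$ from normal $j$-currents in $\Omega$ to normal $(j+1)$-currents in $\Omega'$, and a linear functional $\ang{\cdot}$, vanishing in dimension less than $n$ and with $\ang{\cur\Omega}=1$, such that
\begin{equation}\label{homotopy}
\de hT+h\de T=T-\ang T\cur{\Omega'}\ \text{ in }\Omega',\qquad\mass(hT)+|\ang T|\le C_\beta\mass(T),
\end{equation}
and the following holds. If an $(L,\eta)$-family $Q$ in $\Omega$ is a $(p+q)$-sweepout, then its restriction to a suitable invariant subcomplex is a $p$-sweepout with
\[
\mass(hQ_v)\le\beta L+C_\beta\eta\quad\text{for all vertices }v.
\]
\end{lemma}

\begin{proof}
Let $T_r$ be the mollification of $T$ at a small scale $r$. Averaging the homotopy formula for translations, we get a linear operator $h_1$ with
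\[
\de h_1T+h_1\de T=T-T_r,\qquad\mass(h_1T)\le r\mass(T)\quad\text{in }\Omega'.
\]
View $T_r$ as a smooth $(n-j)$-form. Let $h_2$ be the operator of the Poincar\'e lemma on $\Omega'$, based at its center, with the signs appropriate to $\de$. For $j=n$, let $\ang T$ be the value of $T_r$ at the center. Then $hT:=h_1T+h_2T_r$ satisfies \eqref{homotopy}, and
\[
\mass(hT)\le r\mass(T)+C(\Omega)\sup_{\Omega'}|T_r|.
\]
Since $|\nabla T_r|\le C(n)r^{-n-1}\mass(T)$, there is a finite set of points such that $\sup_{\Omega'}|T_r|\le|f(T)|+r\mass(T)$, where $f(T)\in\R^q$ lists the components of $T_r$ at these points. We fix $r$ with $(1+C(\Omega))r\le\beta$.

Extend $v\mapsto f(Q_v)$ affinely to an odd map $f:X\to\R^q$. Let $X_0$ be the union of the closed simplices on which $f$ has a zero. Along an edge $vv'$, the map changes by $f(\de Q_{vv'})=O(\eta)$. So $|f|=O(\eta)$ on $X_0$, which gives the bound on $hQ_v$.

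On $X\setminus X_0$ we have an odd map to $S^{q-1}$, so $w^q$ vanishes there. If some $P\in\A_p$ vanished on $X_0/\iota$, then $w^qP$ would vanish on $X/\iota$. This is impossible, since $w^qP$ divides an element of $\A_{p+q}$.
\end{proof}

\section{Deducing the main result (Theorem \ref{main}), given Theorems \ref{transplant} and \ref{interp}}\label{sec.main}

We first check that $\omega_p(N)\le Cp^{c/n}$. Let $k\le Cp$ be the largest degree occurring in $\A_p$. Consider the Grassmannian of oriented $c$-planes in $\R^{k+c}$, with the involution reversing orientations. The Euler class of the tautological bundle is represented by an odd integer cocycle $\xi$. On the quotient, $w$ and $\xi$ mod $2$ are the Stiefel--Whitney classes $w_1$ and $w_c$. As $c\ge2$, they satisfy no relation in degree at most $k$ \cite{MS}. This remains true on the $k$-skeleton $X$ of an invariant triangulation.

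For a real cochain $\gamma$, let $\gamma^\sharp$ be obtained by rounding to the nearest integer, with ties resolved towards $0$, so that $\gamma^\sharp$ is odd. Represent the real Euler class by an odd closed form. For a fine triangulation we get $\xi=\xi_\R+\delta\gamma$ with $|\xi_\R|\le1$. Replacing $\xi$ by $\xi-\delta\gamma^\sharp$, we may assume $|\xi|\le C$. Theorem \ref{interp}, applied to $\xi\cur N$ with $\ell\equiv k^{-1/n}$, now gives arbitrarily fine $p$-sweepouts of mass at most $Ck^{c/n}$.

Let $\Omega_1$ be the unit cube and set
\[
\alpha:=\sup_{p\ge1}p^{-c/n}\omega_p(\Omega_1).
\]
This is finite, since $\Omega_1$ is an open subset of a flat torus. It is positive, since $\omega_c(\Omega_1)\ge\eta_0$ by Lemma \ref{cube}. Cutting $\Omega_1$ into $j^n$ equal cubes and using Lemma \ref{LS}, we get $\omega_{j^np}(\Omega_1)\ge j^c\omega_p(\Omega_1)$. As $\omega_p$ is nondecreasing, the supremum is a limit. By scaling,
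\begin{equation}\label{euclid}
\lim_{p\to\infty}p^{-c/n}\omega_p(\Omega)=\alpha\vol(\Omega)^{m/n}\quad\text{for every cube }\Omega.
\end{equation}

Given $\epsilon>0$, we can find $r>0$ and orientation-preserving embeddings
\begin{equation}\label{packing}
f_1,\dots,f_J:\overline K_{1+\epsilon}\to N,\qquad\vol\Big(N\setminus\bigcup_if_i(K_1)\Big)\le C\epsilon,
\end{equation}
with disjoint images, with $J$ as large as we like, and such that $r^{-1}df_i$ distorts lengths by a factor at most $1+\epsilon$. It suffices to cover most of $N$ by disjoint, almost Euclidean coordinate patches, and to fill these with a fine grid. Note that $J(2r)^n=(1+O(\epsilon))\vol(N)$. Lemma \ref{LS} gives
\[
\omega_p(N)\ge J(1+\epsilon)^{-m}\,\omega_{\lfloor p/J\rfloor}(rK_1).
\]
By \eqref{euclid}, letting $p\to\infty$ and then $\epsilon\to0$, we obtain $\liminf_{p}p^{-c/n}\omega_p(N)\ge\alpha\vol(N)^{m/n}$. The matching bound for the $\limsup$ follows in the same way from Theorem \ref{transplant} and \eqref{euclid}. \qed

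\section{Proof of Theorem \ref{transplant} assuming Theorems \ref{squeeze} and \ref{interp}}

\textbf{Step 1 (choice of the data).}
Take $f_1,\dots,f_J$ as in \eqref{packing}. For $J$ large, there are cubes $\Omega'\Subset\Omega$, with $\vol(\Omega)\le(1+C\epsilon)\vol(N)$, such that $\Omega'$ contains $J$ disjoint translates of $rK_{1+\epsilon}$. On the $i$-th translate we use the rescaled map of Theorem \ref{squeeze}, followed by $f_i$. This defines a proper map $G$ from an open subset of $\Omega'$ onto $\mathcal U:=\bigcup_if_i(K_{1+\theta})$. The push-forward $G_\#$ takes currents in $\Omega'$ to currents in $\mathcal U$, commutes with $\de$, and satisfies $G_\#\cur{\Omega'}=\cur{\mathcal U}$.

Define a Lipschitz function $t:N\to[0,1]$ by $t(f_i(y)):=\max\{0,\|y\|-1\}/\theta$ on $\mathcal U$, and $t:=1$ elsewhere. Put $N_a:=\{t<a\}$. The map $G$ is locally $(1+\epsilon)^2$-Lipschitz, and locally $2\epsilon$-Lipschitz on the preimage of $\{t>0\}$. Also, $\vol(\{t>0\})\le C\epsilon$.

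Fix $\chi\in C_c^\infty(N_{7/8};[0,1])$, equal to $1$ near $\overline N_{3/4}$. Let $h$ and $q$ be given by Lemma \ref{flux}, with $\beta:=\epsilon/(1+\sup|d\chi|)$. Next, take $p$ large and $L>\omega_{p+q}(\Omega)$. Let $\rho:=(\epsilon/p)^{1/n}$ and $s\in(0,\rho)$, and fix a triangulation $\T$ adapted to
\[
\ell:=\min\{\rho,\ s+\dist(\cdot,N_{1/2})\}.
\]
For $E\subseteq N$, let $E^*$ be the union of the $n$-simplices meeting $E$. Let $\hat\Delta$ be obtained from $\Delta$ by applying this operation $n+5$ times. The sets $\hat\Delta$ have overlap at most $C$, and $\ell$ is comparable to $\ell_\Delta$ on $\hat\Delta$. Since $p$ is large:
\begin{itemize}
\item if $\Delta$ meets $N_{5/8}$ then $\hat\Delta\subset N_{3/4}$, and otherwise $\ell_\Delta=\rho$;
\item if $\Delta$ meets $N_{3/8}$ then $\hat\Delta\subset N_{1/2}$, where $\ell=s$;
\item if $\Delta$ meets $\{t\ge1/4\}$ then $\hat\Delta\subset\{t>0\}$.
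\end{itemize}

The last parameter is $\eta$. We write $o(1)$ for quantities which tend to $0$ as $\eta\to0$, with the previous data fixed, uniformly in the family and in its simplices.

Take an $(L,\eta)$-family $Q$ in $\Omega$ which is a $(p+q)$-sweepout. We pass to the subcomplex of Lemma \ref{flux}, and then to its $k$-skeleton, where $k\le Cp$ is the largest degree in $\A_p$. Now $Q$ is a $p$-sweepout with $\mass(hQ_v)\le\beta L+o(1)$. The measures $\mu_v:=|G_\#Q_v|$ satisfy
\begin{equation}\label{mu}
\mu_v(N)\le(1+C\epsilon)L,\qquad\mu_v(\{t>0\})\le C\epsilon L.
\end{equation}

\textbf{Step 2 (two extensions to $N$).}
For a normal current $T$ in $\Omega$, define
\[
\Phi T:=\de(\chi\,G_\#hT)+\chi\,G_\#h\de T+\ang T\cur N.
\]
The map $\Phi$ commutes with $\de$, and $\Phi\cur\Omega=\cur N$. By \eqref{homotopy},
\[
\Phi T=\chi\,G_\#T+\ang T(1-\chi)\cur N-(G_\#hT)\res d\chi.
\]
In particular $\Phi T=G_\#T$ on $N_{3/4}$. By the choice of $\beta$, the real family $Q^\R:=\Phi Q$ satisfies
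\begin{equation}\label{real}
|Q^\R_v|(\{t>0\})\le C\epsilon L+o(1),\qquad\mass(Q^\R_\sigma)=o(1)\quad\text{if }\dim\sigma\ge1.
\end{equation}

Write $Q=\xi\cur\Omega+DH$ as in Lemma \ref{cube}. For a.e.\ $a\in(7/8,1)$, all the currents $(G_\#H_\sigma)\res N_a$ are integral in $N$. Then
\[
Q^\Z:=\xi\cur N+D\big((G_\#H)\res N_a\big)
\]
is an integral family in $N$ with the same classes as $Q$, equal to $G_\#Q$ on $N_{7/8}$. We have no control on its mass elsewhere. However, $Q^\R=\xi\cur N+D\Phi H$, so that
\begin{equation}\label{A0}
Q^\Z=Q^\R+DA_0,\qquad\text{where }A_0:=(G_\#H)\res N_a-\Phi H\text{ vanishes on }N_{3/4}.
\end{equation}

\textbf{Step 3 (one measure for each simplex).}
Adjacent cycles are close only in the flat norm, so their weights may be very different. To remedy this, for each vertex $v$ choose $F_v\in\I_{m+1}(N)$, supported in $\overline N_{3/4}$, which minimizes
\[
F\mapsto|Q^\Z_v+\de F|(\overline N_{3/4})+\eta^{-1/2}\mass(F)
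\]
among such currents, up to an error $\eta$. Comparison with $F=0$ gives $\mass(F_v)=o(1)$. Let $\tilde Q:=Q^\Z+DF$. We claim that, if $v,v'$ lie in a common simplex and $E$ is a union of $n$-simplices with $E^*\subset N_{3/4}$, then
\begin{equation}\label{dom}
|\tilde Q_{v'}|(E)\le\mu_v(E^*)+o(1).
\end{equation}
Indeed, $S:=Q^\Z_{v'v}-F_{v'}$ has mass $o(1)$ in $N_{3/4}$. Slicing with the distance from $E$, we find an open set $E\subset Y\subset E^*$ such that
\[
\de(S\res Y)=(Q^\Z_v-\tilde Q_{v'})\res Y+S',\qquad\mass(S')=o(1).
\]
The competitor $F_{v'}+S\res Y$ has mass at most $\mass(F_{v'})+C\eta$. It replaces $\tilde Q_{v'}$ by $Q^\Z_v$ in $Y$, and adds $S'$. Almost minimality of $F_{v'}$ gives \eqref{dom}.

\textbf{Step 4 (deformation and rounding).}
We use two classical operations on $\T$.

The first is the Federer--Fleming deformation \cite{FF}, \cite[\S29]{Si}, in which the center of each radial projection is chosen by averaging within its own simplex. If $T\in\I_j(N)$ has simplicial boundary, it gives $S\in\I_{j+1}(N)$ such that $T+\de S$ is simplicial and $|S|(\Delta)\le C\ell_\Delta|T|(\Delta^*)$ for all $\Delta$.

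The second is the linear map $\Pi T:=\sum_e\ang{T,\varphi_e}\,e$, where $\varphi_e$ is the Whitney form of the $j$-simplex $e$ \cite[Chapter IV, \S27]{Wh}. It sends normal currents to real simplicial chains, commutes with $\de$, and fixes simplicial chains. The coefficient of $\Pi T$ on a $j$-face of $\Delta$ is at most $C\ell_\Delta^{-j}|T|(\Delta^*)$.

For $j=0,\dots,c-1$, let $S^j$ be obtained by deforming $\tilde Q^j+\delta S^{j-1}$, with $S^{-1}:=0$. This is legitimate, since the boundary of $\tilde Q^j+\delta S^{j-1}$ is $\delta(\tilde Q+DS)^{j-1}$, which is simplicial by induction. In the end $\tilde Q+DS$ is a simplicial family; its last component is simplicial by the constancy theorem.

Fix a simplex $\sigma$ of $X$ and a vertex $v\in\sigma$. The currents $\tilde Q_{\sigma'}$ with $\dim\sigma'\ge1$ have mass $o(1)$ in $N_{3/4}$. By \eqref{dom} and induction on $j$, for every $j$-face $\sigma'$ of $\sigma$ and every $\Delta$ meeting $N_{5/8}$ we get
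\begin{equation}\label{S}
|S_{\sigma'}|(\Delta^{***})\le C\ell_\Delta^{j+1}\mu_v(\hat\Delta)+o(1).
\end{equation}

Set $B:=\Pi Q^\R$ and $A:=\Pi(A_0+F+S)$. Applying $\Pi$ and using \eqref{A0}, we have $\tilde Q+DS=B+DA$. Let $A^\sharp$ be obtained by rounding the coefficients of $A$, as in Section \ref{sec.main}, and define
\begin{equation}\label{P}
P:=Q^\Z+D(F+S-A^\sharp)=B+D(A-A^\sharp).
\end{equation}
The first expression shows that $P$ is an integral family with the same classes as $Q$. The second shows that $P$ is simplicial, and that the coefficients of $P-B$ are bounded by $C$. By \eqref{real}, the coefficients of $P^1,\dots,P^c$ are also bounded by $C$.

Call $\Delta$ \emph{light} for $v$ if it meets $N_{5/8}$ and $\mu_v(\hat\Delta)\le\gamma\ell_\Delta^m$, and \emph{heavy} otherwise. Here $\gamma>0$ is small and depends only on $N$. Let $\Delta$ be light. By \eqref{real}, \eqref{A0} and \eqref{S}, on the faces of the simplices in $\Delta^*$ the following coefficients are at most $C\gamma+o(1)$: those of $B_v$, those of $B_{\sigma'}$ for $\dim\sigma'\ge1$, and those of $A_{\sigma'}$ for all $\sigma'\subseteq\sigma$. So $A^\sharp_{\sigma'}$ vanishes there. On the simplices meeting $\Delta$, the corresponding coefficients of $P$ are then integers of modulus less than one. Hence
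\begin{equation}\label{light}
|P_v|(\Delta)=0\quad\text{and}\quad\Delta\cap Z_\sigma=\emptyset\qquad\text{for light }\Delta.
\end{equation}
For heavy $\Delta$ we have $|P_v|(\Delta)\le C|Q^\R_v|(\hat\Delta)+C\ell_\Delta^m$.

\textbf{Step 5 (interpolation).}
Let $P'$ be given by Theorem \ref{interp}, with fineness $\eta$. For each vertex $x$ of $X'$, choose a vertex $v$ of its carrier $\sigma$, and write $P'_x=P_v+\de W$.

Consider the heavy simplices meeting $\{t\ge1/4\}$. Those which meet $N_{5/8}$ are controlled by $\mu_v(\{t>0\})$. The others have size $\rho$ and lie in $\{t>0\}$. By \eqref{mu}, the sum of $\ell_\Delta^m$ over all of them is at most $C\epsilon L+C\epsilon\rho^{-c}$. Together with \eqref{interp.bd}, \eqref{real} and \eqref{light}, this gives
\begin{equation}\label{outside}
\begin{aligned}
|P'_x|(\{t\ge1/4\})&\le C\epsilon L+C\epsilon\rho^{-c}+Ck\rho^m+o(1)\\
&\le C\epsilon L+C\epsilon^{m/n}p^{c/n}+o(1).
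\end{aligned}
\end{equation}

\textbf{Step 6 (restoring the original cycles).}
By \eqref{P}, we have $P'_x=Q^\Z_v+\de V_x$, where $V_x:=F_v+S_v-A^\sharp_v+W$. The simplices meeting $N_{3/8}$ have size $s$, and the sum of $\ell_\Delta^m$ over the heavy ones is at most $CL$. Each coefficient of $A^\sharp$ is at most twice the corresponding one of $A$, in absolute value. So \eqref{interp.bd}, \eqref{S} and \eqref{light} give
\[
|V_x|(N_{3/8})\le\zeta:=Cs(L+k)+o(1).
\]
Choose $a_x\in(1/4,3/8)$ such that the slice of $V_x$ by $t$ at $a_x$ has mass at most $8\operatorname{Lip}(t)\zeta$. Let $V'$ be the $0$-cochain $x\mapsto V_x\res N_{a_x}$, and set $Q':=P'-DV'$.

This family has the same classes as $Q$, so it is a $p$-sweepout of $N$. Its components of positive order have mass at most $\eta+2\zeta$. The cycle $Q'_x$ is the sum of $(G_\#Q_v)\res N_{a_x}$, of $P'_x\res\{t\ge a_x\}$, and of the slice. By \eqref{mu} and \eqref{outside},
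\[
\mass(Q'_x)\le(1+C\epsilon)L+C\epsilon^{m/n}p^{c/n}+8\operatorname{Lip}(t)\zeta+o(1).
\]
Choosing first $s$ and then $\eta$ small, we make $\zeta$ and the $o(1)$ terms as small as we wish. Letting $L\downarrow\omega_{p+q}(\Omega)$ completes the proof. \qed

\section{Proof of Theorem \ref{interp}: interpolation at a linear cost}

The idea is to use different vertices of $X$ in different parts of $N$, and to move the interfaces between these parts one tiny cube at a time.

\textbf{Step 1 (labels).}
Let $\phi_b$ be the barycentric coordinates of $\T$. The functions $\phi_b/\max_{b'}\phi_{b'}$ decompose each $n$-simplex into $n+1$ cubes, and all these cubes are glued face to face. We call them cubes of level $0$. Dyadic subdivision gives cubes and faces of levels $1,\dots,I$, with $I$ to be chosen large. Number the cubes of level $I$ from $1$ to $\nu$, in such a way that those inside any dyadic cube have consecutive numbers.

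Order the $\iota$-orbits of the vertices of $X$; this orders the vertices of each simplex. Let $x=\sum_it_iv_i\in X$, with $v_0<v_1<\cdots$. The cube with number $l$ gets the \emph{label} $v_i$, where $i$ is the least index with $t_0+\dots+t_i\ge l/\nu$. The labels are vertices of the carrier of $x$, and they change at most $k$ times as $l$ increases. For $y\in N$, let $v_x(y)$ be the label of the first closed cube of level $I$ containing $y$.

Let $X'$ be an iterated barycentric subdivision of $X$, so fine that the partial sums $t_0+\dots+t_i$ oscillate by less than $1/\nu$ on each simplex. We order its vertices by orbits as well. For each simplex $\tau$ of $X'$, the functions $v_x$, with $x\in\tau$, agree outside at most $k$ closed cubes of level $I$.

\textbf{Step 2 (definition of $P'$).}
Consider odd functions $R(\tau;v_0,\dots,v_j)$, alternating in the $v_i$, with values in cellular chains of level $I$. Here $\tau=(x_0<\dots<x_i)$ is a simplex of $X'$, and $v_0,\dots,v_j$ span a simplex of $X$ together with the carrier of $\tau$. Let $\delta$ be the coboundary in the variables $v_i$, and $\delta'$ the one in $\tau$. In this section, $D$ is the operator \eqref{D} built from $\de$ and $\delta'$. It commutes with $\delta$. Define
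\[
(\kappa R)(\tau;v_1,\dots,v_j):=\sum_vR(\tau;v,v_1,\dots,v_j)\res\{v_{x_0}=v\}.
\]
The sets $\{v_{x_0}=v\}$ partition $N$, so $\delta\kappa R+\kappa\delta R=R$ for $j\ge1$.

View $P^j$ as such a function, equal to $P_{v_0\dots v_j}$ if $\tau$ is a vertex and to $0$ otherwise. Then $DP^j=\de P^j=\delta P^{j-1}$. Set
\[
R^c:=P^c,\qquad R^j:=P^j-D\kappa R^{j+1}\quad(j=c-1,\dots,0).
\]
We have $\delta R^c=0$. If $\delta R^{j+1}=0$, then $\delta\kappa R^{j+1}=R^{j+1}$, and so
\[
\delta R^j=DP^{j+1}-DR^{j+1}=0.
\]
Hence $\delta R^0=0$, which means that $P'_\tau:=R^0(\tau;v)$ does not depend on $v$. Also $DP'=DP^0=0$, so $P'$ is a family over $X'$. At a vertex $x$,
\[
P'_x=P_v+\de W,\qquad W:=-(\kappa R^1)(x;v).
\]
Each of $\kappa,\de,\delta'$ increases the largest coefficient of a cellular chain by a factor at most $C$. So $W$, $\de W$, and the chains $P'_\tau$ with $\dim\tau\ge1$ have multiplicities at most $CC_0$. Moreover, these operators are local in $N$. In particular, $W$ is supported in $Z_\sigma$.

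\textbf{Step 3 (fineness and classes).}
Suppose that the functions $v_x$, with $x\in\tau$, agree on an open set. By downward induction on $j$, on that set $R^j$ takes the same values at all vertices of $\tau$, and vanishes on its faces of positive dimension. Hence, for $\dim\tau\ge1$, the chain $P'_\tau$ is supported in at most $k$ cubes of level $I$. Its mass is less than $\eta$ if $I$ is large.

If $\dim\tau=c$, then $P'_\tau=\pm((\delta'\kappa)^cP^c)(\tau;v)$. Take $y$ in the interior of a cube of level $I$, and let $a_i:=v_{x_i}(y)$. At the point $y$, the operator $\kappa$ just inserts the label of the first vertex. Since $P^c$ is alternating, induction on $i$ gives
\[
(\kappa(\delta'\kappa)^iP^c)(x_0,\dots,x_i;\,\cdot\,)=P^c(a_i,\dots,a_0,\,\cdot\,)\quad\text{at }y.
\]
Taking $v=a_0$, we get $P'_\tau(y)=\pm P_{a_0\dots a_c}(y)$. The map $x\mapsto v_x(y)$ on vertices is simplicial from $X'$ to $X$, and it is equivariantly homotopic to the identity by straight segments. So $P'$ and $P$ have the same classes.

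\textbf{Step 4 (the mass bound).}
Fix a vertex $x$. Call a dyadic cube \emph{split} if the cubes of level $I$ inside it do not all have the same label. There are at most $k$ split cubes of each level, and none of level $I$. Call an open dyadic face of level $i$ \emph{exposed} if $i=0$, or if it lies in a split cube of level $i-1$. Call it \emph{final} if, in addition, it is not a face of a split cube of level $i$. We note three facts:
\begin{itemize}
\item the facets of an exposed face are exposed;
\item an exposed face which is not final is the sum of its exposed children, so every exposed face is a sum of final ones;
\item $v_x$ is constant on each final face, since all its points lie in the same cubes of that level, none of which is split.
\end{itemize}
Thus the integer combinations of final faces include the simplicial chains of $\T$, and they are preserved by $\de$ and by restriction to the level sets of $v_x$. It follows that $W$ and $\de W$ are carried by exposed faces, of dimensions $j=m+1$ and $j=m$ respectively.

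Inside $E\cap Z_\sigma$, the $j$-faces of level $0$ have total measure at most $C\sum\ell_\Delta^j$, with the sum taken as in \eqref{interp.bd}. The exposed $j$-faces of level $i\ge1$ which meet $E$ lie in at most $k$ cubes of size $C2^{-i}r$. So they have total measure at most $Ck(2^{-i}r)^j$. Since $m\ge1$, we can sum over $i$. The bound on the multiplicities now gives \eqref{interp.bd}. \qed

\section{Proof of Theorem \ref{squeeze}: a map which contracts near the boundary}

\textbf{Step 1 (contraction along a separating set).}
Let $\beta>0$ be small. We construct a $1$-Lipschitz map $g:\R^n\to\R^n$, with $|g(y)-y|<\epsilon/(4n)$, and a compact set $V\supseteq\overline K_1$, such that $g$ is locally $2n^2\beta$-Lipschitz on an open set $Y$ with
\[
\de V\subset Y\subseteq Y_0:=\{1+\epsilon/4<\|y\|<1+3\epsilon/4\}.
\]
Start from $V_0:=\overline K_{1+\epsilon/2}$. For $i=1,\dots,n$, suppose that we have a compact set $V_{i-1}$ and an open set $Y_{i-1}\supset\de V_{i-1}$. Choose linearly independent unit vectors $\nu_{i1},\dots,\nu_{in}$ within distance $\beta$ of the coordinate vector $e_i$. Tile $\R^n$ by congruent parallelepipeds with these normals, and let $V_i$ be the union of the closed tiles meeting $V_{i-1}$. If the tiles are small, then $\de V_i\subset Y_{i-1}$. Moreover, $\de V_i$ lies in finitely many hyperplanes with normals $\nu_{ij}$.

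For each $j$, surround the hyperplanes with normal $\nu_{ij}$ by disjoint slabs of half-width $b_{ij}$. Let $g_{ij}$ be the map which collapses these slabs:
\[
g_{ij}(y):=y-\phi_{ij}(y\cdot\nu_{ij})\,\nu_{ij},
\]
where $\phi_{ij}(0)=0$ and $\phi_{ij}'$ is the indicator function of the corresponding intervals. This map is $1$-Lipschitz, and it moves points by at most the total width of the slabs. Let $Y_i$ be the set of points of $Y_{i-1}$ which, for some $j$, are at distance less than $b_{ij}/2$ from one of the hyperplanes with normal $\nu_{ij}$. It is open and contains $\de V_i$.

Set $V:=V_n$, $Y:=Y_n$, and
\[
g:=g_{11}\circ\dots\circ g_{1n}\circ g_{21}\circ\dots\circ g_{nn}.
\]
The widths are chosen in the order in which the factors are written. We let them decrease so fast that the factors to the right of $g_{ij}$ move points by less than $b_{ij}/2$ in total, and that $g$ moves points by less than $\epsilon/(4n)$.

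The map $g$ is piecewise affine. On each piece, $dg$ is a product of $n^2$ matrices, each equal to $\mathrm{Id}$ or to $\mathrm{Id}-\nu_{ij}\otimes\nu_{ij}$. At points of $Y$, for every $i$ the second alternative occurs for some $j$. If each $\nu_{ij}$ is replaced by $e_i$, the product therefore vanishes. Each replacement changes the product by at most $2\beta$. Hence $|dg|\le2n^2\beta$ a.e.\ on $Y$.

\textbf{Step 2 (the collar).}
Choose $b>0$ such that the closed $b$-neighborhood of $\de V$ lies in $Y$. Let $\psi:=\dist(\cdot,V)/b$ and $O:=\{\psi<1\}$, so that $O\Subset K_{1+\epsilon}$. With $\pi$ the nearest point projection onto $\overline K_1$, define
\[
G(y):=(1+\theta\psi(y))\,\pi(g(y)).
\]
On $V$ we have $\|G\|\le1$. On $\overline O\setminus V$ we have $\|g\|>1$, and so $\|G\|=1+\theta\psi$. Thus $G:O\to K_{1+\theta}$ is proper, and $\{\|G\|>1\}\subseteq Y$. On $\de O$ we have $G(y)\cdot y>0$, so the linear homotopy to the identity avoids the origin, and $G$ has degree one.

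The Lipschitz constant of $G$ is at most $1+\theta+\theta\sqrt n/b$. On $\{\|G\|>1\}$ it is locally at most $2n^2\beta(1+\theta)+\theta\sqrt n/b$. Choosing first $\beta$ and then $\theta$ small completes the proof. \qed

\end{document}
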